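\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\X}{\mathbb X}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\result}[2]{\medskip\noindent{\bf #1.} {\em #2}\par\medskip}

\begin{document}
\title{Memoir on the Hinges of Articulated Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{(Introduction)}

Which closed polyhedra can change their shape while every facet keeps its own? Bricard \cite{Br} answered this question of Stephanos for octahedra in Euclidean $3$-space. He found three types. Their edges obey special relations, and all of them intersect themselves. Gaifullin \cite{G2} extended the classification to the cross-polytopes of Euclidean space $\E^n$, the sphere $\Sph^n$ and Lobachevsky space $\Lambda^n$.

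Less is known when the combinatorial type is not prescribed. In $\E^3$, Gallet, Grasegger, Legersk\'y and Schicho \cite{GGLS1} proved that an edge whose dihedral varies lies on a cycle of edges whose lengths, suitably signed, add up to zero. The {\em bellows conjecture} asserts that the volume is constant during a flexion. It was proved in $\E^3$ by Sabitov \cite{Sab}. Gaifullin proved it in $\E^n$ \cite{G1}, for bounded polyhedra in $\Lambda^n$ with $n$ odd \cite{G4}, and for very short edges in all three geometries \cite{G5}. It fails on the sphere \cite{Al,G3}. Two questions were left open in \cite{G4}: the Lobachevsky spaces of even dimension, and polyhedra with vertices at infinity.

In this Memoir I find the form that Bricard's relations take for an arbitrary polyhedron, in each of the three geometries and each dimension $n\ge3$: the hinges that turn form cycles which can be laid flat in a space of dimension $n-2$ (Theorem 1). Two consequences follow.
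\begin{enumerate}
\item {\em The bellows conjecture holds in $\Lambda^n$ for every $n\ge3$, even when some vertices lie at infinity} (Theorems 2 and 3). This settles both questions.
\item {\em A flexible polyhedron with no $n$ vertices in an $(n-2)$-plane has at least $2n$ vertices, and has exactly $2n$ only if it is a cross-polytope. In $\E^n$ and $\Lambda^n$, every embedded bipyramid is rigid, and so is every embedded polyhedron with at most $2n+1$ vertices} (Theorems 4--6).
\end{enumerate}
In $\E^3$ the last two statements are due to Connelly \cite{Co} and Maksimov \cite{Ma}, and the number $2n+1=7$ cannot be increased \cite{GGLS2}.

Several ideas are borrowed. Valuations entered the subject in \cite{CSW}, and \cite{GGLS1} obtains its cycles at a point at infinity of the complexified motion. Attaching a tree to such a point is the method of Culler and Shalen \cite{CS}. Schl\"afli's formula, the exponentials of the dihedrals and Liouville's theorem are combined in \cite{G4,GI}. The new step is the construction of the cycles in Sections 3 and 4.

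\section{(The dihedral and its exponential)}

Let $n\ge3$, and let $\X^n$ be $\E^n$, $\Sph^n$ or $\Lambda^n$. A {\em polyhedron} is a finite simplicial complex $K$, pure of dimension $n-1$, whose vertices are placed in $\X^n$ so that every facet is a non-degenerate simplex. Each {\em ridge}, or face of dimension $n-2$, must lie in exactly two facets. The facets must be coherently oriented and connected to one another through ridges. The polyhedron is {\em embedded} if the resulting map $K\to\X^n$ is injective. A {\em flexion} is a continuous motion of the vertices preserving the lengths of the edges. The polyhedron is {\em flexible} if some flexion changes a dihedral, and {\em rigid} otherwise.

I represent $\X^n$ in a real vector space $W$ with a non-degenerate scalar product. The sphere is the locus $\la x,x\ra=1$ in $\R^{n+1}$, and $\Lambda^n$ is a sheet of $\la x,x\ra=-1$ in $\R^{n,1}$. The space $\E^n$ is the locus $\la x,x\ra=0$, $\la x,\omega\ra=-1$ in $\R^{n+1,1}$, where $\omega$ is a fixed null vector; here $-2\la x,y\ra$ is the squared distance. In each case distance and scalar product determine each other.

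An ordered face $\alpha$ will also stand for the list of its vertices, preceded by $\omega$ in the Euclidean case. The span $W_\alpha$ of this list is non-degenerate, and $W_\alpha^\perp$ is positive definite of dimension $n-\dim\alpha$. Fix a determinant on $W$ equal to $\pm1$ on orthonormal bases. A positively ordered facet $\sigma$ has a unit normal $\mu$ with $\det(\sigma,\mu)>0$.

Let the ridge $\rho$ separate the facets $\sigma,\sigma'$, with normals $\mu,\mu'$. Order it so that $\sigma=(\rho,v)$ and $\sigma'=-(\rho,v')$. I call $v,v'$ the {\em apexes} of $\rho$. Write
\[
v=y+h\nu,\qquad v'=y'+h'\nu',
\]
with $y,y'\in W_\rho$, $h,h'>0$, and unit vectors $\nu,\nu'\in W_\rho^\perp$. During a flexion, $h,h'$ and the coordinates of $y,y'$ in the basis $\rho$ are constant. The dihedral $\theta_\rho$ is defined by
\[
\nu'=\nu\cos\theta_\rho+\mu\sin\theta_\rho,\qquad
\mu'=\nu\sin\theta_\rho-\mu\cos\theta_\rho .
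\]
These formulas are symmetric in the two facets. They give
\begin{equation}\label{apex}
\la v,v'\ra=\la y,y'\ra+hh'\cos\theta_\rho .
\end{equation}
Put $w_\rho=\exp(i\theta_\rho)$, $e=(\nu+i\mu)/\sqrt2$ and $f=(\nu-i\mu)/\sqrt2$. Then
\begin{gather}
\la e,e\ra=\la f,f\ra=0,\qquad \la e,f\ra=1,\qquad
\det(\rho,e,f)=-iD_\rho,\label{frame}\\
(\nu'-i\mu')/\sqrt2=w_\rho^{-1}e,\qquad(\nu'+i\mu')/\sqrt2=w_\rho f,\label{turn}
\end{gather}
where $D_\rho$ is a positive constant. Once the edge lengths are fixed, all these vectors, and $w_\rho^{\pm1}$, are polynomials in the coordinates of the vertices.

Hold one facet still. The positions with given edge lengths form a semialgebraic set. Two points of one component of this set are joined by a piecewise analytic semialgebraic path \cite{BCR}. It therefore suffices to study a flexion along a non-constant analytic semialgebraic arc, and I shall always do so. A flexible polyhedron has such arcs arbitrarily close to it.

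The coordinates of the vertices along the arc generate over $\C$ a field of transcendence degree one. This is the field of meromorphic functions on a compact Riemann surface $\Gamma$. The polynomial identities above remain true on $\Gamma$.

\section{(The articulated solid angle and its tree)}

Fix a point $p\in\Gamma$ with local parameter $z$, and put
\[
F=\C((z)),\qquad O=\C[[z]],\qquad k_\rho=\ord_p w_\rho .
\]
Each vertex is now a vector of $W\otimes F$. Let $M_\alpha$ be the $O$-module generated by the list $\alpha$. To a facet $\sigma$ attach the lattice $L_\sigma=M_\sigma\oplus O\mu$. For a ridge $\rho$, ordered as above, consider the distinct lattices
\[
L^j=M_\rho\oplus Oz^{-j}e\oplus Oz^jf\qquad(j\in\mathbb Z).
\]
We have $L_\sigma=L^0$, and $L_{\sigma'}=L^{k_\rho}$ by (\ref{turn}). Letting $j$ run from $0$ to $k_\rho$ gives a path of $|k_\rho|$ {\em steps} from $L_\sigma$ to $L_{\sigma'}$. Interchanging the two facets reverses this path.

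Now take a face $\tau$ of dimension $n-3$. The facets containing it form one or more closed rings, each an articulated solid angle. On going round a ring, the paths of the successive ridges join into a closed walk.

For $\rho\supset\tau$ we have $M_\rho=M_\tau\oplus Og$, where $g$ is the unit normal to $\tau$ within $\rho$. Every lattice of the walk is thus the sum of $M_\tau$ and a lattice
\[
Oz^{-j}e\oplus Oz^jf\oplus Og
\]
of one and the same space $T=M_\tau^\perp$, of dimension three over $F$. All the bases $(z^{-j}e,z^jf,g)$ have the same Gram matrix. Since $g$ may be replaced by $-g$, these lattices lie in one orbit of $SO(T)$.

Identify $T$ with the space of binary quadratic forms, a chosen basis of this kind being proportional to the monomials. Then $SO(T)=PGL_2(F)$, and the stabilizer of the chosen lattice is $PGL_2(O)$. The matrix $\operatorname{diag}(1,z)$ multiplies the two null basis vectors by $z^{\pm1}$. Our lattices are therefore vertices, and our steps are edges, of the graph of homothety classes of lattices in $F^2$. This graph is a tree \cite[Ch.~II, \S1.1]{Se}. Hence:

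\result{Lemma 1}{The walk round a face of dimension $n-3$ takes each step as often in one direction as in the other.}

\section{(Deformability in general)}

Let $\varepsilon=(L,L')$ be a step occurring in the path of some ridge. Form the chain $C_\varepsilon$, the sum of all ridges whose paths contain this step. Orient each of them so that $\sigma=(\rho,v)$, where the path from $L_\sigma$ meets $L$ before $L'$.

{\em This chain is a cycle.} Indeed, write a ring about $\tau$ as $\sigma_i=(\tau,u_i,u_{i+1})$. The ridge $(\tau,u_i)$ has coefficient $+1$ if the walk from $\sigma_i$ to $\sigma_{i-1}$ goes from $L$ to $L'$. It has coefficient $-1$ if that walk goes from $L'$ to $L$, and $0$ otherwise. These coefficients add up to zero by Lemma 1. Up to sign, their sum over the rings is the coefficient of $\tau$ in $\partial C_\varepsilon$.

To lay this cycle flat, consider the complex vector space
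\[
R=(L\cap L')\big/z(L+L').
\]
For any ridge $\rho$ of $C_\varepsilon$ we can write
\begin{equation}\label{step}
L=M_\rho\oplus OE\oplus OE^*,\qquad L'=M_\rho\oplus Oz^{-1}E\oplus OzE^*.
\end{equation}
Here $(E,E^*)=(z^{-j}e,z^jf)$ if $k_\rho>0$, and $(E,E^*)=(z^jf,z^{-j}e)$ if $k_\rho<0$. Thus $z(L+L')/zL$ is the null line of $L/zL$ spanned by $E$, and $R$ is the quotient of its orthogonal by the line itself. The scalar product, taken modulo $z$, passes to $R$, and $M_\rho/zM_\rho\to R$ is an isomorphism.

Every vertex $u$ of $C_\varepsilon$ lies in $L\cap L'$, and so has an image $\varphi(u)\in R$. The same holds for $\omega$. {\em A scalar product that is constant during the flexion is preserved by $\varphi$.}

The space $R$ also carries a volume form,
\[
\Delta(x_1,x_2,\dots)=i\det(x_1,x_2,\dots,E,E^*)\bmod z .
\]
This form does not depend on $\rho$. Modulo $z$, the vector $E$ is determined by $\varepsilon$ up to a factor. Then $E^*$ is determined up to the inverse factor and a vector orthogonal to $E$, and neither change affects the determinant. By (\ref{frame}),
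\begin{equation}\label{sign}
\Delta(\varphi(\rho))=\sgn(k_\rho)\,D_\rho .
\end{equation}

It remains to return to real space. The real span $R_\rho$ of the list $\varphi(\rho)$ has the same Gram matrix as $W_\rho$, so it is a model of $\X^{n-2}$. Suppose that two ridges $\rho,\rho'$ of $C_\varepsilon$ share a face $\tau$ of dimension $n-3$. Let $g,g'$ be the unit normals to $\tau$ within them. Their images are unit vectors orthogonal to the non-degenerate hyperplane of $R$ spanned by $\varphi(\tau)$. Hence $\varphi(g')=\pm\varphi(g)$, and $R_\rho=R_{\rho'}$.

Divide $C_\varepsilon$ into its components, two ridges being joined when they share an $(n-3)$-face. Each component is a cycle, and $\varphi$ carries its vertices into a single real model of $\X^{n-2}$, oriented by $\Delta$. In the Lobachevsky case they lie on one sheet, because adjacent vertices have negative scalar product.

Let us call {\em flat cycle} a non-zero cycle $\sum\pm\rho$ of ridges, connected through $(n-3)$-faces, together with a map $\varphi$ of its vertices into the oriented $\X^{n-2}$ preserving all distances that are constant during the flexion. Choosing one direction for each step, and using (\ref{sign}), we obtain the following.

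\result{Theorem 1}{For each $p\in\Gamma$ there is a finite family of flat cycles such that every ridge $\rho$ belongs to exactly $|k_\rho|$ of them. In each of these, $\varphi$ lays $\rho$ down with the orientation $\sgn k_\rho$.}

A non-constant $w_\rho$ has a zero. So every ridge whose dihedral varies lies in a flat cycle composed of such ridges.

One further property will be needed. Let $o_L(x)$ be the largest $r$ with $x\in z^rL$. Since $\nu=(e+f)/\sqrt2$, the apexes of $\rho$ satisfy $o_{L^j}(v)=-|j|$ and $o_{L^j}(v')=-|k_\rho-j|$. For a ridge of $C_\varepsilon$ this gives
\[
o_{L'}(v)<o_L(v)\le0,\qquad o_L(v')<o_{L'}(v')\le0 .
\]
These inequalities involve only the vertex and the step. Consequently:

\result{Lemma 2}{The apexes of the ridges of $C_\varepsilon$ do not lie in $L\cap L'$, and so are not vertices of $C_\varepsilon$. They fall into two disjoint classes, and each ridge has one apex in each class.}

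\section{(Constancy of the volume)}

Write $|\rho|$ for the $(n-2)$-dimensional volume of a ridge, and $\Omega_m$ for the volume of $\Sph^m$. Integrate the volume form of $\X^{n-2}$ over a flat cycle. In $\E^{n-2}$ and $\Lambda^{n-2}$ the form is exact, because $n-2\ge1$, and the integral is zero. On the sphere it is $\Omega_{n-2}$ times the degree of $\varphi$. Summing over the cycles of Theorem 1, we find at every point of $\Gamma$
\begin{equation}\label{zero}
\sum_\rho k_\rho|\rho|=0\quad\text{in }\E^n\text{ and }\Lambda^n,\qquad
\sum_\rho k_\rho|\rho|\in\Omega_{n-2}\mathbb Z\quad\text{in }\Sph^n.
\end{equation}

Suppose that real numbers $c_\rho$ satisfy $\sum c_\rho k_\rho=0$ at every point. The singularities of $\sum c_\rho\log|w_\rho|$ then cancel, so this function is harmonic on the compact surface $\Gamma$. It is therefore constant, and $\sum c_\rho\,dw_\rho/w_\rho=0$. Along the real arc this reads
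\begin{equation}\label{const}
\sum_\rho c_\rho\,d\theta_\rho=0 .
\end{equation}

The {\em volume} $V$ of a polyhedron, embedded or not, is the sum of the oriented volumes of the cones over its facets from an arbitrary point. On the sphere it is defined modulo $\Omega_n$. In curvature $\kappa=\pm1$, Schl\"afli's formula \cite{Mi,G4} states that
\begin{equation}\label{schl}
dV=\frac{\kappa}{n-1}\sum_\rho|\rho|\,d\theta_\rho .
\end{equation}
It follows from the formula for a simplex by adding the cones, since the signed angles about each interior ridge add up to a multiple of $2\pi$. In $\Lambda^n$, by (\ref{zero}), we may take $c_\rho=|\rho|$. This proves the bellows conjecture.

\result{Theorem 2}{For every $n\ge3$, the volume of a polyhedron in $\Lambda^n$ is constant during any flexion.}

We may equally take $c_\rho=\chi(|\rho|)$, for any $\Q$-linear map $\chi:\R\to\Q$. Hence the Dehn invariant $\sum|\rho|\otimes\theta_\rho$ is constant as well. This was known for odd $n$ and for short edges \cite{GI}.

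{\em Degenerate facets.} Theorem 2 remains true if facets are allowed to be degenerate, as they are in \cite{G4}. Such facets contribute nothing to $V$. Group the non-degenerate ridges into classes, two of them being joined when they belong to one degenerate facet. Each class lies in an $(n-2)$-plane and moves as a rigid body. The boundary of a degenerate facet covers this plane with total signed multiplicity zero almost everywhere. The same is therefore true of the ridges of the class, counted as they occur in the boundaries of the non-degenerate facets.

At the initial instant, choose a hyperplane arrangement in which every face is a union of cells, and subdivide it barycentrically. Let each small $(n-1)$-simplex of a non-degenerate facet move with that facet. Within each class, the small boundary simplices can be glued in pairs having the same position and opposite orientations. Each pair stays together during the motion. After a further barycentric subdivision we have a finite union of polyhedra with non-degenerate facets. Their total volume is $V$, and Theorem 2 applies to each.

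{\em The sphere.} Choose $\chi$ with $\chi(\Omega_{n-2})=1$, and take $c_\rho=|\rho|-\Omega_{n-2}\,\chi(|\rho|)$. Since $(n-1)\Omega_n=2\pi\Omega_{n-2}$, formulas (\ref{zero})--(\ref{schl}) give
\[
\frac{V}{\Omega_n}=\sum_\rho r_\rho\frac{\theta_\rho}{2\pi}+\text{const},\qquad r_\rho=\chi(|\rho|)\in\Q .
\]
Moreover $V$ is constant unless some flat cycle has non-zero degree, and such a cycle must cover $\Sph^{n-2}$. So {\em the volume is constant whenever the ridges with varying dihedral have total volume less than $\Omega_{n-2}$}. This bound is sharp, as a triangulated lune between two hinged hemispheres shows.

\section{(The case of vertices at infinity)}

Now allow some vertices in $\Lambda^n$ to lie at infinity, the facets being non-degenerate. In a flexion each facet is carried by a continuous family of isometries, and those of two adjacent facets agree on their common ridge. For $n\ge4$ this agreement is automatic, since an isometry fixing the vertices of a ridge fixes the ridge pointwise. For $n=3$ it says that the hinges do not slide. It cannot be omitted, because ideal tetrahedra of different volumes have congruent faces.

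Split vertices, if necessary, so that the facets at each vertex are connected through ridges at that vertex. Represent an ideal vertex by a future null vector, and let it be carried by the isometries of the incident facets. Scalar products along edges are then constant, and Section 2 applies.

If $n\ge4$, every face $\tau$ of dimension $n-3$ has at least two vertices, so $W_\tau$ is still non-degenerate. Sections 3 and 4 hold unchanged, with $\varphi$ taking values in the closure of $\Lambda^{n-2}$. In the projective model, a flat cycle covers almost every point with signed multiplicity zero, so (\ref{zero}) holds. Formula (\ref{schl}) remains valid \cite{Mi}, and $V$ is constant.

Let $n=3$. Formula (\ref{schl}) is still true if $|\rho|$ denotes the signed length of the edge, cut off at a horosphere about each ideal vertex \cite{Mi}. I use the horosphere $-2\la x,v\ra=1$ about $v$. We must prove (\ref{zero}) for these lengths, although Lemma 1 is no longer available at ideal vertices.

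Identify $W\otimes\C$ with $\C^2\otimes\C^2$ so that
\[
-2\la s\otimes s',r\otimes r'\ra=[s,r][s',r'],
\]
the bracket being the determinant. Null vectors are then pure tensors. For an edge $\rho=(u,v)$, let $\xi_+,\xi_-$ be the future null vectors representing the ends of its line on the sides of $v$ and $u$. Choose them with constant coordinates in the basis $u,v$, and with $-2\la\xi_+,\xi_-\ra=1$. For $x=u,v$ write $x=\alpha_x\xi_++\beta_x\xi_-$. Then $|\rho|=\log(\alpha_v\beta_u)$, and $\alpha_x\beta_x=1$ if $x$ is finite.

Over $F$ write $\xi_+=s\otimes s'$ and $\xi_-=r\otimes r'$, with $[s,r]=[s',r']=1$. The two null lines normal to $\rho$ are spanned by $s\otimes r'$ and $r\otimes s'$. The value of $\det(\xi_-,\xi_+,s\otimes r',r\otimes s')$ is the same for all edges. By (\ref{frame}), after interchanging the tensor factors once and for all if necessary, $e$ is therefore always a multiple of $s\otimes r'$. Thus
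\[
L^j=(Os+Oz^mr)\otimes(Os'+Oz^{-m}r'),\qquad m=j+\text{const}.
\]
The homothety class of each factor is determined by $L^j$. So each step projects to an edge in each of two copies of the tree of $F^2$. When $k_\rho>0$, the path runs towards the end $s$ in the first tree and away from the end $s'$ in the second. When $k_\rho<0$ it does the opposite.

For each directed edge $\eta$ of either tree, with reverse $\bar\eta$, choose a vector $y_\eta$ whose end lies ahead of $\eta$, in such a way that $[y_\eta,y_{\bar\eta}]=\pm1$. Let $\lambda$ denote the logarithm of the modulus of the leading coefficient of a non-zero Laurent series. Put
\[
Q(x;\eta,\eta')=\lambda\big(-2\la x,y_{\bar\eta}\otimes y_{\bar\eta'}\ra\big).
\]

Consider the step of $\rho$ between $m$ and $m+1$, and direct its two projections $\eta,\eta'$ towards $s,s'$. Write $y_\eta=as+br$ and $y_{\bar\eta}=cs+dr$, and use primes for the second tree. The positions of these ends mean that
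\[
\ord\frac ba>m\ge\ord\frac dc,\qquad
\ord\frac{b'}{a'}>-m-1\ge\ord\frac{d'}{c'} .
\]
From $ad-bc=\pm1$ we get $\lambda(ad)=0$, and likewise $\lambda(a'd')=0$. Also $\ord(dd')<\ord(cc')$ and $\ord(aa')<\ord(bb')$. Therefore
\begin{align*}
Q(v;\eta,\eta')&=\lambda(\alpha_vdd'+\beta_vcc')=\log\alpha_v+\lambda(dd'),\\
Q(x;\bar\eta,\bar\eta')&=\lambda(\alpha_xbb'+\beta_xaa')=\log\beta_x+\lambda(aa')\qquad(\beta_x\ne0).
\end{align*}
Taking $x=u$, and then $x=v$, we obtain
\begin{align}
Q(v;\eta,\eta')+Q(u;\bar\eta,\bar\eta')&=|\rho|,\label{len}\\
Q(v;\eta,\eta')+Q(v;\bar\eta,\bar\eta')&=0\quad\text{if $v$ is finite}.\label{odd}
\end{align}
By (\ref{len}), $\sum k_\rho|\rho|$ is the sum, over all vertices $v$ and all steps of the walk round $v$, of the terms $\sgn(k_\rho)\,Q(v;\eta,\eta')$. I claim that each vertex contributes zero.

If $v$ is finite, let $\zeta,\zeta'$ be the projections of a step, directed as the walk traverses them. By (\ref{odd}), its term equals $Q(v;\zeta,\bar\zeta')$ for either sign of $k_\rho$, and changes sign when the step is reversed. The terms cancel by Lemma 1.

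If $v=s_v\otimes s_v'$ is ideal, then $\eta,\eta'$ point towards the fixed ends $s_v,s'_v$, and
\[
Q(v;\eta,\eta')=\lambda([s_v,y_{\bar\eta}])+\lambda([s'_v,y_{\bar\eta'}]).
\]
Each summand depends only on an undirected edge of one tree, and $\sgn k_\rho$ records the direction in which that edge is traversed. The projection of the walk to each tree is closed, so both sums vanish. This proves (\ref{zero}), and with it:

\result{Theorem 3}{For every $n\ge3$, the volume of a polyhedron in $\Lambda^n$ with some or all of its vertices at infinity is constant during any flexion.}

From now on all vertices are finite.

\section{(The least number of vertices)}

Let $C$ be a non-zero simplicial $k$-cycle with non-degenerate simplices, placed in a space of constant curvature. Let $\varphi$ map its vertices to the $k$-dimensional space of the same curvature, preserving the lengths of the edges. The case $k=0$ will arise only on a sphere, and the coefficients are then required to add up to zero. Call a pair of vertices {\em broken} if $\varphi$ changes their distance. I make one of two hypotheses:
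\begin{enumerate}
\item[(a)] no $k+2$ vertices of $C$ lie in a $k$-plane;
\item[(b)] $C$ is embedded, and lies in a Euclidean space, a Lobachevsky space or an open hemisphere.
\end{enumerate}

The link of a vertex $v$ is a non-zero $(k-1)$-cycle in the sphere of directions at $v$, and $\varphi$ induces a map of its vertices to $\Sph^{k-1}$. By the law of cosines, two neighbours of $v$ form a broken pair in the link exactly when they do so in $C$. Hypothesis (a) passes to every link. Hypothesis (b) passes to the link of an {\em extreme} vertex, that is, a vertex of the convex hull of $C$.

If $k=0$, any two vertices form a broken pair, since their distance is neither $0$ nor $\pi$. Let $k\ge1$. A set of vertices containing no broken pair lies in a $k$-plane. Under (a) there is therefore a broken pair $v,v'$, as $C$ has at least $k+2$ vertices. Under (b) there is a broken pair $v,v'$ of extreme vertices, since a non-zero $k$-cycle cannot be embedded in a convex part of a $k$-plane. In both cases $v'$ is not in the link of $v$. Induction on this link gives $k+1$ disjoint broken pairs.

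If these are all the vertices, each $k$-simplex of $C$ contains one vertex from each pair. Then $C$ is a multiple of the boundary of the cross-polytope having these pairs as diagonals.

Suppose finally that (b) holds and that $C=a*D-b*D$ is a suspension, where $*$ denotes the join. If $k\ge1$, it is not contained in the segment $ab$, so it has an extreme vertex other than $a,b$. The link of that vertex is again a suspension with poles $a,b$. Descending to $k=0$, we see that this pair is broken. We have proved:

\result{Lemma 3}{Under (a) or (b), $C$ has at least $2k+2$ vertices. If it has exactly that number, it is a cross-polytope with all its diagonals broken. Under (b), the poles of a suspension form a broken pair.}

Apply this to a flat cycle $C$ given by Theorem 1, with $k=n-2$. The distance of a broken pair must vary during the flexion. The cycle has at least $2n-2$ vertices, and Lemma 2 supplies at least two more.

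Call a polyhedron a {\em bipyramid} with poles $a,b$ if each facet contains exactly one of these two vertices. If $C$ has only two apexes $a,b$, then $a*C-b*C$ is a non-zero cycle made of facets of $K$. As the facets are connected through ridges, it is all of $K$. So $K$ is the bipyramid over $C$, and by (\ref{apex}) the distance between its poles varies.

\result{Theorem 4}{A flexible polyhedron in $\X^n$, no $n$ of whose vertices lie in an $(n-2)$-plane, has at least $2n$ vertices. If it has exactly $2n$, it is a cross-polytope all of whose diagonals vary, and so is one of those classified in \cite{G2}.}

Some such hypothesis is needed. The bipyramid over the boundary of a degenerate $(n-1)$-simplex has only $n+2$ vertices, and its halves turn freely about the plane of the simplex.

\section{(The case of the bipyramid)}

In this section and the next, $\X^n$ is $\E^n$ or $\Lambda^n$. The volume is constant during a flexion, by \cite{Sab,G1} in the first case and by Theorem 2 in the second. An embedded polyhedron has non-zero volume: by Alexander duality its complement has two components, and it winds once about the bounded one.

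Suppose that the scalar product $X=\la a,b\ra$ of the poles of a bipyramid varies. I follow the idea of Connelly \cite{Co}, which is to separate the terms of the volume by their branch points. Taking cones from $a$, we write $V$ as a sum of oriented volumes of simplices $(\rho,a,b)$, where $\rho$ runs over the ridges containing neither pole. By (\ref{apex}), such a simplex exists for $X$ in an interval $[X_\rho^-,X_\rho^+]$, and its volume is
\[
\sqrt{(X-X_\rho^-)(X_\rho^+-X)}\;G_\rho(X).
\]
In $\E^n$ the factor $G_\rho$ is constant. In $\Lambda^n$ it is a constant multiple of the integral of $(-\la x,x\ra)^{-(n+1)/2}$ with respect to the barycentric coordinates of $x$, over the affine simplex of $W$ with these vertices. There $-\la x,x\ra\ge1$, so $G_\rho$ is analytic on a neighbourhood of the closed interval.

Work near a value $X_0$ attained by the flexion and interior to all the intervals, so that the signs of the terms are fixed. Let $X_1<\dots<X_r$ be the distinct right endpoints. Grouping the terms accordingly gives
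\[
V=\sum_{j=1}^r\sqrt{X_j-X}\;H_j(X),
\]
with $H_j$ analytic near $[X_0,X_j]$. This identity continues up to $X_1$. There the constant $V$ and all terms but the first are analytic, which forces $H_1=0$ identically. We may now continue up to $X_2$, and so on. All the $H_j$ vanish, and $V=0$.

Suppose instead that $X$ is constant during a flexion of an embedded bipyramid. By (\ref{apex}), each ridge whose dihedral varies contains a pole. A flat cycle made of such ridges has the form $a*D-b*D$. By Lemma 3 the pair $a,b$ is broken, which contradicts the constancy of $X$.

\result{Theorem 5}{In $\E^n$ and $\Lambda^n$, a flexible bipyramid whose poles vary in distance has volume zero, and every embedded bipyramid is rigid. In particular, every flexible cross-polytope has volume zero and intersects itself.}

For the last assertion, note that if a dihedral of a cross-polytope varies, so does a diagonal, and its ends may be taken as poles. The vanishing of the volume was known for cross-polytopes of the simplest type \cite{G3}.

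\section{(The case of $2n+1$ vertices)}

I first locate the self-intersections of a cross-polytope whose diagonals $a_ib_i$ all vary. Choose an interior instant $t_0$ of the arc at which no dihedral is $0$ or $\pi$, and no $\la a_i,b_i\ra$ has zero derivative. By Theorem 5, two of its points coincide. Their barycentric coordinates give a non-trivial relation
\begin{equation}\label{rel}
\sum_i(\alpha_ia_i+\beta_ib_i)=0,\qquad\alpha_i\beta_i\le0\ \text{ for all }i,
\end{equation}
taken modulo $\omega$ in the Euclidean case. Conversely, the positive and negative terms of such a relation give a common point of two disjoint faces.

Choose (\ref{rel}) so that the set $J$ of indices with $\alpha_i\beta_i<0$ is as small as possible. It is not empty, since facets are non-degenerate. It has more than one element, since no dihedral is zero. Let $\tau$ be a face with one vertex from each pair outside $J$, including those which occur in the relation.

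The vertices of $\tau$ and of the pairs in $J$ are $n+|J|$ vectors in a space of dimension $n+1$. If $|J|\ge3$, they satisfy a second, independent relation, which cannot involve $\tau$ alone. Adding a multiple of it, until one of the $2|J|$ coefficients first vanishes, would make $J$ smaller. Hence $|J|=2$; say $J=\{1,2\}$.

Now let $\tau$ be {\em any} face with one vertex from each of the other pairs. The projections of $a_1,b_1,a_2,b_2$ to the three-dimensional space $W_\tau^\perp$ satisfy at $t_0$ a linear relation $\delta=(\alpha_1,\beta_1,\alpha_2,\beta_2)$. No coefficient vanishes, since no dihedral is $0$ or $\pi$. Their Gram matrix $G(t)$ is positive semidefinite. Its only varying entries differ by constants from $X=\la a_1,b_1\ra$ and $Y=\la a_2,b_2\ra$. Therefore
\[
0\le\tfrac12\,\delta^{T}G(t)\,\delta
=\alpha_1\beta_1\big(X(t)-X(t_0)\big)+\alpha_2\beta_2\big(Y(t)-Y(t_0)\big).
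\]
This function is not identically zero. Otherwise $G(t)\delta=0$ for all $t$, and the first row would make $X$ constant.

The function has a minimum at $t_0$, so $(\alpha_1\beta_1,\alpha_2\beta_2)$ is orthogonal to $(X'(t_0),Y'(t_0))$. The vectors obtained in this way from different faces $\tau$ are thus proportional. The factors are positive, since the functions are non-negative and not zero. Both products are negative for one $\tau$, hence for all. Lifting $\delta$ to a relation (\ref{rel}), we conclude:

\result{Lemma 4}{There are two diagonals such that, for every $(n-3)$-face $\tau$ disjoint from them, the four facets containing $\tau$ fail to be embedded at the instant $t_0$.}

Let now $K$ be embedded and flexible, with at most $2n+1$ vertices. Take an arc of embedded positions and a flat cycle $C$ from Theorem 1. If $C$ had only two apexes, $K$ would be a bipyramid, contrary to Theorem 5. By Lemmas 2 and 3, $C$ is therefore a cross-polytope on a set $U$ of $2n-2$ vertices, all its diagonals vary, and there are three apexes. One of them, $a$, is alone in its class. The ridges of $C$ form two non-empty sets $C_b,C_c$, according as the second apex is $b$ or $c$.

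The distances $ab$ and $ac$ vary, by (\ref{apex}). Neither these nor the diagonals of $C$ can be edges. So a facet of $K$ containing no ridge of $C$ has the form $(\tau,b,c)$, where $\tau$ separates a ridge of $C_b$ from one of $C_c$. Every such separating $\tau$ gives a facet, because the ridge $(\tau,b)$ must lie in two facets. In particular $bc$ is an edge.

The vertices $b,c$ cannot both be adjacent to all of $U$. Suppose they were. Take an $(n-3)$-face $\tau$ of $C$, and let $uu'$ be the diagonal it misses. If the projections of $b,c$ to $W_\tau^\perp$ were independent, they would determine those of $u,u'$ up to reflection in their plane, and the distance $uu'$ would be constant. So $c$ lies in the plane spanned by $b$ and $\tau$. Letting $\tau$ run over the $(n-3)$-faces of one ridge of $C_b$, we find that $c$ coincides with $b$, which is impossible.

We may thus assume that $c$ is not adjacent to some $u\in U$. Then every ridge of $C$ containing $u$ belongs to $C_b$. Let $u'$ be opposite to $u$. If every ridge containing $u'$ belonged to $C_c$, the ends of any other diagonal of $C$ would be the poles of a bipyramid equal to $K$. This is excluded by Theorem 5. Hence there is a face $\tau_0$ for which both $(\tau_0,u)$ and $(\tau_0,u')$ belong to $C_b$.

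It follows that $b$ is adjacent to all of $U$. The cross-polytope $K'=a*C-b*C$ therefore flexes along with $K$, and all its diagonals vary. Its facets are non-degenerate. Otherwise $b$ would be a constant linear combination of the list of a ridge of $C$, and would lie in $L\cap L'$, contrary to Lemma 2.

Apply Lemma 4 to $K'$. If neither of the two diagonals is $ab$, choose $\tau$ containing $a$. If they are $ab$ and $uu'$, choose $\tau=\tau_0$. If they are $ab$ and another diagonal, choose $\tau$ containing $u$. In each case the four facets of $K'$ containing $\tau$ belong to $K$, which is embedded. This contradiction proves:

\result{Theorem 6}{In $\E^n$ and $\Lambda^n$, every embedded polyhedron with at most $2n+1$ vertices is rigid.}

\section{(Discussion)}

All these results come from one fact: at a pole of the complexified motion, the turning hinges arrange themselves into flat cycles. In an octahedron with no three vertices collinear, such a cycle is one of the three equatorial quadrilaterals. Laying it on a line gives $\pm\ell_1\pm\ell_2\pm\ell_3\pm\ell_4=0$, which in Bricard's first two types comes from the equality of the edges in pairs. For general polyhedra in $\E^3$ one recovers the zero sums of \cite{GGLS1}. For bipyramids in $\Lambda^3$ a relation of this kind was found by Slutskiy \cite{Sl}.

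Theorem 1 also shows where the three geometries differ. A flat cycle can have non-zero volume only by covering a whole sphere $\Sph^{n-2}$. The parity of $n$ plays no part. In the plane there are no faces of dimension $n-3$ to make the hinges cancel, and the area of an articulated polygon does vary.

Theorem 1 gives necessary conditions only, and does not classify flexible polyhedra of arbitrary type. Theorem 6 is sharp in $\E^3$, but I do not know whether it is sharp for $n\ge4$. Whether any embedded flexible polyhedron exists in $\E^n$ or $\Lambda^n$ for those dimensions is not decided here.

\end{document}
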